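\documentclass[english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\n}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
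\title{An Explicit Spectral Gap for Thin Groups at Almost All Levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The congruence quotients of a Zariski dense subgroup of $\SL_2(\Z)$ are
expanders, but a usable value for the gap has been available only when
the subgroup is close to being a lattice. We prove an explicit gap for
every subgroup, at all levels outside a set of power-saving density: the
new eigenvalues of a random walk are at most $\rho^{1/6}+\epsilon$, where
$\rho$ is its spectral radius on the infinite group. A similar bound holds
in every simply connected simple group over a number field. For convex
cocompact hyperbolic surfaces and $3$-manifolds of critical exponent
$\delta$, the new spectral parameters are at most $11\delta/12+\epsilon$,
with no restriction on $\delta$. The proof establishes, on average over
the level, a variant of the Sarnak-Xue path counting property. It uses no
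product theorem.
\end{abstract}

\maketitle

\section{Introduction}

A line of work that starts with Bourgain and Gamburd (\cite{BG}, and
later e.g.~\cite{BGS,BV,SGV}) shows that Zariski dense subgroups of
semisimple groups have expanding congruence quotients. How large the gap
is has remained an open problem, unless the subgroup is large enough for
lattice point counting to apply. In this paper we give an explicit bound
for all subgroups, at almost all levels. We first state it for free
subgroups of $\SL_2(\Z)$, where it is a case of
Theorem~\ref{thm:main} below.

\begin{theorem}\label{thm:example}
Let $S\subset\SL_2(\Z)$ consist of $l\ge2$ free generators of a free group
and their inverses, and put $q=2l-1$. For every $\epsilon>0$ there is
$\eta>0$ such that the following holds for all but $O(Q^{1-\eta})$ of the
primes $p\le Q$. Every eigenvalue $\lambda$ of the normalized adjacency
operator of $\mathrm{Cayley}(\SL_2(\mathbb{F}_p),S)$ on the functions of
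sum zero satisfies
\[
|\lambda|\le\left(\frac{2\sqrt q}{q+1}\right)^{1/6}+\epsilon .
\]
\end{theorem}

The bound is the sixth root of the Ramanujan bound, and the size of the
matrices in $S$ does not appear in it. For the generators
$\left(\begin{smallmatrix}1&\pm3\\0&1\end{smallmatrix}\right),
\left(\begin{smallmatrix}1&0\\\pm3&1\end{smallmatrix}\right)$ of
Lubotzky's 1-2-3 problem it gives $|\lambda|<0.977$.

We recall what was known. Kowalski (\cite{Kow}) made the argument of
\cite{BG} explicit, but the resulting gap is extremely small, because of
the losses in the product theorem and in the Balog-Szemer\'edi-Gowers
lemma. Breuillard and Gamburd (\cite{BrG}), and recently Becker and
Breuillard in general (\cite{BB2}), obtained a gap which is uniform over
all generating sets, outside a small set of primes. Their constant is not
explicit.

Gaps of a reasonable size come from the method of Sarnak and Xue
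(\cite{SX}), which plays an upper bound for the number of closed paths
against the high multiplicity of a new eigenvalue. Let
$\Gamma\subset\SL_2(\Z)$ have critical exponent $\delta$, and write the
Laplace eigenvalues as $s(1-s)$. Gamburd (\cite{Gam}) proved that for
$\delta>5/6$ the new eigenvalues at large prime level have $s\le5/6$.
Calder\'on and Magee (\cite{CM}) obtained $s\le\delta/6+2/3+\epsilon$ for
Schottky groups with $\delta>4/5$. Under the generalized Riemann
hypothesis, Soares (\cite{Soa}) treated the Hecke covers of Schottky
surfaces with $\delta>3/4$, for almost all primes. See \cite{Mag} for
higher dimensions. All these works bound the number of points of $\Gamma$
by the number of points of a lattice containing it, and this is the reason
that $\delta$ has to be large.

We now fix the general setting. Let $K$ be a number field and let
$\OO=\OO_K[1/a]$ for an integer $a\ge1$. Ideals are non-zero ideals of
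$\OO$, and $|\fq|=|\OO/\fq|$. Let $G\subset\SL_N$ be a connected, simply
connected, absolutely almost simple $K$-group, of dimension $m$ and
absolute rank $r$. We take $a$ so that $G$ extends to a smooth closed
subgroup scheme over $\OO$ with fibers of the same type, and we write
$G_\fq=G(\OO/\fq)$.

Let $\mu$ be a symmetric, finitely supported probability measure on
$G(\OO)$, and let $\Gamma$ be the group generated by its support. We write
$\mu^n$ for the $n$-th convolution power, and $\mu^n_\fq$ for its image in
$G_\fq$. Norms of functions on discrete sets refer to the counting
measure. For a representation $\pi$ we put
$\pi(f)=\sum_\gamma f(\gamma)\pi(\gamma)$. Implied constants may depend
on $G$, $\OO$, $\mu$ and on fixed parameters such as $\epsilon$, but not
on $n$ or on the level.

\begin{defn}
An irreducible unitary representation of $G_\fq$ is \emph{new} if it does
not factor through $G_{\fq'}$ for a proper divisor $\fq'$ of $\fq$. A set
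of ideals is \emph{sparse} if, for some $\eta>0$, it has $O(Q^{1-\eta})$
elements of norm at most $Q$. The \emph{spectral radius} of $\mu$ is
\[
\rho=\rho(\mu)=\sup_H\n{\mu}_{\ell^2(\Gamma/\Gamma\cap H)\to\ell^2(\Gamma/\Gamma\cap H)},
\]
where $H$ runs over the proper algebraic subgroups of $G_{\overline K}$.
\end{defn}

A sparse set has density zero among the ideals, and it contains a
proportion zero of the primes. For $G=\SL_2$ the groups $\Gamma\cap H$ are
amenable, so $\rho$ is Kesten's spectral radius of $\mu$ on
$\ell^2(\Gamma)$. In general $\rho<1$ when $\Gamma$ is Zariski dense, by
\cite{BB1}; we do not use this fact in the proofs.

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ there is a sparse set of ideals, outside of which
every new representation $\pi$ of $G_\fq$ satisfies
\[
\n{\pi(\mu)}\le\rho^{\frac{2r}{m(m+1)}}+\epsilon .
\]
For $G=\SL_2$ the exponent is $1/6$.
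\end{theorem}

The second theorem is about the Laplacian. Fix an embedding $K\subset\C$,
and let $\Gamma\subset\SL_2(\OO)$ be a non-elementary convex cocompact
subgroup of $\SL_2(\R)$ or of $\SL_2(\C)$, acting on $\HH^d$ with $d=2$ or
$d=3$ respectively. Cocompact lattices are allowed. We call $\lambda$ a
\emph{new eigenvalue of level $\fq$} if there are a new representation
$(\pi,V)$ of $\SL_2(\OO/\fq)$ and a non-zero $\varphi\colon\HH^d\to V$ with
\[
\varphi(\gamma x)=\pi(\gamma)\varphi(x)\quad(\gamma\in\Gamma),\qquad
\Delta\varphi=\lambda\varphi,\qquad|\varphi|\in L^2(\Gamma\backslash\HH^d).
\]
For a prime $\fp$, every eigenvalue of $\Gamma(\fp)\backslash\HH^d$ whose
multiplicity is larger than on $\Gamma\backslash\HH^d$ is new in this
sense.

\begin{theorem}\label{thm:hyperbolic}
Let $\delta$ be the critical exponent of $\Gamma$. For every $\epsilon>0$
there is a sparse set of ideals, outside of which every new eigenvalue
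$s(d-1-s)$ with $\frac{d-1}2<s\le d-1$ satisfies
\[
s\le\frac{11}{12}\,\delta+\epsilon .
\]
\end{theorem}

Here are two consequences.
\begin{itemize}
\item If $\delta<\frac6{11}(d-1)$, then outside a sparse set of levels
there are no new eigenvalues below $(d-1)^2/4$. In other words, the
analogue of Selberg's conjecture holds for $\Gamma$ at almost all levels.
\item The holonomy of a closed orientable hyperbolic $3$-manifold can be
conjugated into some $\SL_2(\OO)$, whether or not the manifold is
arithmetic. At almost all primes, its principal congruence covers have no
new eigenvalues below $11/36-\epsilon$. For closed surfaces with algebraic
holonomy the constant is $11/144$.
\end{itemize}

We do not treat every level, and our method cannot do so, since it
averages over the level. The exceptional set may depend on $\mu$ or
$\Gamma$. For Schottky groups with $\delta>8/9$ the bound of \cite{CM} is
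better than ours.

\subsection*{The Weak Flattening Property}

Our starting point is the work of Golubev and Kamber (\cite{GK}). They
show that the Sarnak-Xue density of eigenvalues in a family of graphs is
equivalent to a \emph{weak injective radius property}, which bounds the
number of closed paths of logarithmic length. They then verify this
property for graphs whose spectrum is out of reach, by averaging an
algebraic fact: a non-scalar matrix fixes at most two points of the
projective line.

For a Cayley graph, counting closed paths of length $2n$ is the same as
bounding $\n{\mu^n_\fq}_2$. We do not know how to prove the optimal bound
for this norm. The main point of this paper is that the optimal bound can
be proved for the $\ell^{1+1/m}$-norm, by an algebraic argument averaged
over the level, and that this weaker count still gives a gap.

\begin{defn}
We say that $\mu$ has the \emph{weak flattening property with parameters
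$\kappa,\epsilon$} at level $\fq$ if for every $n\ge0$
\[
\n{\mu^n_\fq}_{1+1/m}\le|\fq|^{\epsilon}\left(\kappa^n+|\fq|^{-\frac m{m+1}}\right).
\]
\end{defn}

The second term is the size of the norm of the uniform measure on $G_\fq$.
The first one is an upper bound for the norm of $\mu^n$ on the infinite
group when $\kappa\ge\rho^{2/(m+1)}$.

\begin{theorem}\label{thm:flat}
For every $\kappa>\rho^{2/(m+1)}$ and $\epsilon>0$, the weak flattening
property with parameters $\kappa,\epsilon$ holds outside a sparse set of
levels.
\end{theorem}

The proof has two parts. We show that a set of matrices which is badly
distributed modulo many primes lies on a hypersurface of controlled
degree. We also show that the random walk avoids every hypersurface, up to
a degree which is exponential in $n$.

The first part uses the determinant method of Bombieri and Pila
(\cite{BP}), in the $p$-adic form of Heath-Brown (\cite{HB}) and with many
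primes at once, as in Salberger (\cite{Sal}). It is close in spirit to the
larger sieve (\cite{Gal}) and to Walsh's inverse sieve theorem
(\cite{Wal}). The exponent $1+1/m$ is the one that appears in the Kakeya
maximal inequality over finite fields (\cite{EOT}). The second part
intersects translates of a subvariety, as in the zero estimates of
transcendence theory (\cite{Ph}). Its closest predecessor is the
anti-concentration theorem of Becker and Breuillard (\cite{BB1}), which is
also based on quasi-regular representations. What we need in addition is a
precise exponent in the degree. Averaging over the modulus was used to
study mixing in, e.g., \cite{BrG,EV}.

\subsection*{Structure of the Paper}

The applications come first: in Section~\ref{sec:app} we deduce
Theorems~\ref{thm:example}, \ref{thm:main} and \ref{thm:hyperbolic} from
Theorem~\ref{thm:flat}. Section~\ref{sec:prelim} collects some facts about
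degrees and ideals. The estimate for hypersurfaces is proved in
Section~\ref{sec:zero}, and the determinant argument is in
Section~\ref{sec:det}. In Section~\ref{sec:flat} we pass from one prime to
general levels and prove Theorem~\ref{thm:flat}.

\section{Congruence Graphs and Hyperbolic Manifolds}\label{sec:app}

The following lemma is the multiplicity argument of \cite{SX}, for the
$\ell^{1+1/m}$-norm.

\begin{lem}\label{lem:operator}
Let $\kappa>\rho^{2/(m+1)}$ and $\epsilon>0$. Outside a sparse set of
levels, for every new representation $\pi$ of $G_\fq$, every $n\ge0$ and
every $f\colon\Gamma\to\C$ with $|f|\le\mu^n$,
\[
\n{\pi(f)}\le|\fq|^{\frac{m-r}{m+1}+\epsilon}\left(\kappa^n+|\fq|^{-\frac m{m+1}}\right).
\]
\end{lem}

\begin{proof}
Let $\psi(g)=\langle\pi(g)v,w\rangle$ for unit vectors $v,w$. Then
$|\psi|\le1$, and $\n\psi_2^2=|G_\fq|/\dim\pi$ by Schur orthogonality.
Hence $\n\psi_{m+1}^{m+1}\le|G_\fq|/\dim\pi$, and H\"older's inequality
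gives
\[
\n{\pi(f)}\le\left(\frac{|G_\fq|}{\dim\pi}\right)^{\frac1{m+1}}\n{\mu^n_\fq}_{1+1/m}.
\]
By smoothness, $|G_\fq|\le|\fq|^{m+o(1)}$. If $\fp$ divides $\fq$ exactly
once, then $G_\fp$ is a direct factor of $G_\fq$, and the corresponding
tensor factor of $\pi$ is non-trivial. It has dimension $\gg|\fp|^r$ by
Landazuri and Seitz (\cite{LS}). By Lemma~\ref{lem:rankin} below, for any
fixed $\alpha>0$ and outside a sparse set, the product of these primes has
norm $\gg|\fq|^{1-\alpha}$. Thus
$\dim\pi\ge|\fq|^{r(1-\alpha)-o(1)}$. Take $\alpha$ small and apply
Theorem~\ref{thm:flat} with $\epsilon/2$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:example} and \ref{thm:main}]
We may assume that $\rho<1$. Let $\rho^{2/(m+1)}<\kappa<1$, and let $n$ be
the least integer with $\kappa^n\le|\fq|^{-m/(m+1)}$. Since $\pi(\mu)$ is
self-adjoint, Lemma~\ref{lem:operator} with $f=\mu^n$ and a small
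$\epsilon'$ gives
\[
\n{\pi(\mu)}^n\le2|\fq|^{-\frac r{m+1}+\epsilon'}.
\]
Therefore $\n{\pi(\mu)}\le\kappa^{(r-(m+1)\epsilon')/m}+o(1)$ as
$|\fq|\to\infty$ outside a sparse set. Taking $\kappa$ close to
$\rho^{2/(m+1)}$ proves Theorem~\ref{thm:main}. In
Theorem~\ref{thm:example} we have $m=3$, $r=1$ and $\rho=2\sqrt q/(q+1)$
by Kesten (\cite{Kes}), and at prime level every non-trivial irreducible
representation is new.
\end{proof}

\begin{rem}
For a positive proportion of all ideals, the bound of
Theorem~\ref{thm:main} holds for \emph{every} non-trivial irreducible
representation of $G_\fq$. Indeed, such a representation is new at some
divisor of $\fq$ other than $\OO$. The ideals with no prime factor of norm
at most $y$ have density $\gg1/\log y$. Those with an exceptional divisor
of norm greater than $y$ have upper density $\ll y^{-\eta}$, which is
smaller for large $y$.
\end{rem}

We turn to Theorem~\ref{thm:hyperbolic}. We use the ball model of $\HH^d$
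with origin $o$, and write $t(x)=\dist(o,x)$, $|\gamma|=t(\gamma o)$ and
$B(R)=\{\gamma\in\Gamma:|\gamma|\le R\}$.

\begin{lem}\label{lem:balls}
Let $\sigma>11\delta/12$. For $\fq$ outside a sparse set there is
$R_\fq\asymp\log|\fq|$ such that $\n{\pi(f)}\ll e^{\sigma R_\fq}$ for every
new representation $\pi$ of level $\fq$ and every $f$ with
$|f|\le1_{B(R_\fq)}$.
\end{lem}

\begin{proof}
By convex cocompactness, the segment from $o$ to $\gamma o$ stays within a
bounded distance of $\Gamma o$. So there is $C_0$ such that for all
$R_0,n\ge1$, every element of $B(nR_0)$ is a product of $n$ elements of
$S=B(R_0+C_0)$. If $\mu$ is the uniform measure on $S$, this says that
$1_{B(nR_0)}\le|S|^n\mu^n$.

We have $|S|=e^{(\delta+o(1))R_0}$ with $\delta>0$ (\cite{Sul}). The group
$\Gamma$ is word-hyperbolic, so it has the rapid decay property
(\cite{dlH,Jol}): the convolution norm on $\ell^2(\Gamma)$ of a function
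supported on $B(R)$ is at most $C(1+R)^C$ times its $\ell^2$-norm. Hence
$\rho(\mu)\le|S|^{-1/2+o(1)}$. Given a small $\epsilon$, fix $R_0$ so large
that $|S|\le e^{(\delta+\epsilon)R_0}$ and
$\kappa=|S|^{-1/4+\epsilon}>\rho(\mu)^{1/2}$.

Let $n$ be the least integer with $|S|^n\ge|\fq|^3$, and put
$R_\fq=nR_0$. By Lemma~\ref{lem:operator},
\[
\n{\pi(f)}\ll|\fq|^3\cdot|\fq|^{1/2+\epsilon}\cdot|\fq|^{-3/4+3\epsilon}=|\fq|^{11/4+4\epsilon}.
\]
Since $|\fq|^3\le e^{(\delta+\epsilon)R_\fq}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic}]
Put $\sigma=11\delta/12+\epsilon/2$. Let $\fq$ be large and as in
Lemma~\ref{lem:balls}, and let $\varphi$ be a new eigenfunction with
eigenvalue $\lambda=s(d-1-s)$, where $s>\frac{d-1}2$ and
$s\ge\sigma+\epsilon/2$. We show that $\varphi=0$. The constants below do
not depend on $s$, $\fq$ or $\pi$.

Let $\Omega$ be the domain of discontinuity on the sphere, which may be
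empty. The action of $\Gamma$ on $\HH^d\cup\Omega$ is proper and
cocompact. Choose $\psi\ge0$, smooth on the closed ball and supported in a
compact set $U\subset\HH^d\cup\Omega$ containing $o$, with
$\sum_\gamma\psi(\gamma^{-1}x)=1$ on $\HH^d\cup\Omega$. The set
$E=\{\beta\in\Gamma:\beta U\cap U\ne\emptyset\}$ is finite. Below, $x$ and
$y$ denote points of $U\cap\HH^d$.

For all but finitely many $\gamma$, the Euclidean distance from $U$ to
$\gamma^{\pm1}U$ is bounded below. For such $\gamma$, the distance formula
in the ball model gives
\begin{equation}\label{eq:gromov}
\dist(x,\gamma y)\ge|\gamma|+t(x)+t(y)-O(1).
\end{equation}
In particular $\dist(x,\Gamma o)=t(x)+O(1)$. Also, for $\beta\in E$ the
hyperbolic gradient and Laplacian of $\psi\circ\beta^{-1}$ at $y$ are
$O(e^{-t(y)})$.

Let $R=R_\fq-\max_{\beta\in E}|\beta|$ and
$\chi=\sum_{|\gamma|\le R}\psi\circ\gamma^{-1}$, so that $\chi=1$ on $U$.
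Both $\chi\varphi$ and $u=(\Delta-\lambda)(\chi\varphi)$ lie in
$L^2(\HH^d)$. As $\lambda$ is below the spectrum of $\HH^d$,
\[
\varphi(x)=\int_{\HH^d}g_s(x,z)u(z)\,dz
=\sum_{\gamma\in\Gamma}\int_U\psi(y)g_s(x,\gamma y)u(\gamma y)\,dy ,
\]
where the Green function satisfies $g_s(x,z)\ll e^{-s\dist(x,z)}$ for
$\dist(x,z)\ge1$.

Let $E_\gamma=\{\beta\in E:|\gamma\beta|\le R\}$. For $E'\subset E$ put
$\chi_{E'}=\sum_{\beta\in E'}\psi\circ\beta^{-1}$ and
$u_{E'}=(\Delta-\lambda)(\chi_{E'}\varphi)$. Then on $U$ we have
\[
u(\gamma y)=\pi(\gamma)u_{E_\gamma}(y),\qquad
|u_{E'}(y)|\ll e^{-t(y)}\left(|\varphi(y)|+|\nabla\varphi(y)|\right),
\]
and $u_{E'}=0$ on $U$ if $E'$ is empty or equal to $E$. So only elements
with $R-O(1)\le|\gamma|\le R_\fq$ contribute. For fixed $x,y,E'$, apply
Lemma~\ref{lem:balls} to the function
$\gamma\mapsto g_s(x,\gamma y)1_{E_\gamma=E'}$, which is
$O(e^{-s(R+t(x)+t(y))})$ by \eqref{eq:gromov}. We get
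\begin{equation}\label{eq:contract}
e^{st(x)}|\varphi(x)|\ll e^{(\sigma-s)R}\int_Ue^{-(s+1)t(y)}
\left(|\varphi(y)|+|\nabla\varphi(y)|\right)dy .
\end{equation}

The integral is finite by the Cauchy-Schwarz inequality, so
$M=\sup_xe^{st(x)}|\varphi(x)|$ is finite. As $|\varphi|$ is
$\Gamma$-invariant, $|\varphi(z)|\ll Me^{-s\dist(z,\Gamma o)}$ on all of
$\HH^d$. The same bound holds for $|\nabla\varphi|$, by the local gradient
estimate applied to the functions $\langle\varphi,v\rangle$ with $|v|=1$.
Since $2s+1\ge d$, the integral in \eqref{eq:contract} is therefore $O(M)$.
Thus $M\ll e^{-\epsilon R/2}M$, and $M=0$ when $|\fq|$ is large.
\end{proof}

\section{Preliminaries on Degrees and Ideals}\label{sec:prelim}

Varieties are taken over $\overline K$, and degrees refer to the embedding
of $G$ in the space of $N\times N$ matrices. Let $\mathcal R_D$ be the
space of restrictions to $G$ of polynomials of degree at most $D$. Then
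$\dim\mathcal R_D\asymp(D+1)^m$. Left translations are linear maps, so they
preserve $\mathcal R_D$ and the degrees of subvarieties. We say that
$Y\subset G$ is \emph{defined in degree $D$} if it is the common zero set
of a subset of $\mathcal R_D$. A proper subset of $G$ which is defined in
degree $0$ is empty.

\begin{lem}\label{lem:degrees}
Let $0\le j<m$.
\begin{enumerate}
\item If $Y\subsetneq G$ is defined in degree $D$, then its
$j$-dimensional irreducible components have total degree $\ll D^{m-j}$.
\item A union of $j$-dimensional irreducible subvarieties of $G$, of total
degree $\Delta$, lies in a proper subset of $G$ which is defined in degree
$\ll\Delta^{1/(m-j)}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), start with $G$. Whenever a component is not contained in $Y$, cut
it by a defining polynomial that does not vanish on it. By B\'ezout's
theorem this does not increase the sum of $\deg(W)D^{\dim W}$ over the
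components $W$. At the end all the components of $Y$ have appeared.

For (2), Chardin's bound (\cite{Ch}) says that the restrictions of the
polynomials of degree at most $D$ to an irreducible variety $W$ of
dimension $j$ form a space of dimension at most $\deg(W)\binom{D+j}j$. So a
non-zero element of $\mathcal R_D$ vanishes on the union as soon as
$\dim\mathcal R_D>\Delta(D+1)^j$.
\end{proof}

\begin{lem}\label{lem:rankin}
Fix $A\ge2$ and $\alpha>0$. For $Q\le|\fq|<2Q$ write $\fq=\fa\fb$, where
$\fb$ is the product of the primes of norm greater than $y=(\log Q)^A$
which divide $\fq$ exactly once. Then $|\fa|\le Q^\alpha$, except for at
most $Q^{1-\alpha/(2A)+o(1)}$ ideals $\fq$.
\end{lem}

\begin{proof}
Put $\beta=1/(2A)\le1/4$. The number of exceptions is
$\ll\sum_{|\fa|>Q^\alpha}Q/|\fa|\le Q^{1-\alpha\beta}\sum_\fa|\fa|^{\beta-1}$,
where $\fa$ runs over the ideals in which every prime of norm greater than
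$y$ appears at least twice or not at all. The last sum is at most
\[
\prod_{|\fp|\le y}\left(1-|\fp|^{\beta-1}\right)^{-1}
\prod_\fp\left(1+O(|\fp|^{2\beta-2})\right)
=\exp\left(O(y^\beta\log y)\right)=Q^{o(1)}.\qedhere
\]
\end{proof}

\section{Random Walks and Hypersurfaces of Large Degree}\label{sec:zero}

Put $\theta=2/(m+1)$. By H\"older's inequality,
\begin{equation}\label{eq:finite}
\n{\mu^n}_{1+1/m}\le\n{\mu^n}_1^{1-\theta}\n{\mu^n}_2^\theta\le\rho^{\theta n},
\end{equation}
so a finite set $Z$ has $\mu^n(Z)\le\rho^{\theta n}|Z|^{1/(m+1)}$. We show
that a hypersurface of degree $D$ obeys almost the same bound as a set of
$D^m$ points. To deal with composite levels, we allow a different
hypersurface in each coset of a finite index normal subgroup.

\begin{prop}\label{prop:zero}
Let $\kappa>\rho^\theta$, and let $\phi\colon\Gamma\to F$ be a homomorphism
to a finite group. For each $\omega\in F$ let $Y_\omega\subsetneq G$ be
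defined in degree $D_\omega\ge0$. Then for every $n\ge0$,
\[
\mu^n\left\{\gamma:\gamma\in Y_{\phi(\gamma)}\right\}\ll\kappa^n[D],
\qquad\text{where }[D]=\Big(\sum_{\omega\in F}D_\omega^m\Big)^{\frac1{m+1}}.
\]
The implied constant depends only on $G$, $\mu$ and $\kappa$.
\end{prop}

Write $\dim_\gamma Y$ for the largest dimension of a component of $Y$
through $\gamma$. For $0\le j\le m-1$ let
\[
\mathcal E_j=\left\{\gamma\in\Gamma:\gamma\in Y_{\phi(\gamma)},\
\dim_\gamma Y_{\phi(\gamma)}\le j\right\}.
\]
Let $a_j(n)$ be the least constant such that
$\mu^n(\mathcal E_j)\le a_j(n)[D]$ for all choices of $F$, $\phi$,
$Y_\omega$ and $D_\omega$. Since the $D_\omega$ are integers, $a_j(n)\le1$.
We have to bound $a_{m-1}(n)$. By Lemma~\ref{lem:degrees}(1) the set
$\mathcal E_0$ has $O([D]^{m+1})$ elements, so \eqref{eq:finite} gives
\begin{equation}\label{eq:base}
a_0(n)\ll\rho^{\theta n}.
\end{equation}

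\begin{lem}\label{lem:recursion}
There are a constant $C$, and a constant $C_t$ for each $t\ge1$, such that
for $1\le j\le m-1$ and $n\ge t$,
\[
a_j(n)\le Ct\rho^{\theta t}\,a_{m-1}(n-t)+C_t\,a_{j-1}(n-t).
\]
\end{lem}

\begin{proof}
For $y\in\Gamma$ let $T(y)=\{g\in\supp\mu^t:gy\in\mathcal E_j\}$, so that
\begin{equation}\label{eq:split}
\mu^n(\mathcal E_j)=\sum_y\mu^{n-t}(y)\,\mu^t(T(y)).
\end{equation}
For a non-empty $T\subset\supp\mu^t$ put
\[
Y^T_\omega=\bigcap_{g\in T}g^{-1}Y_{\phi(g)\omega},\qquad
D^T_\omega=\max_{g\in T}D_{\phi(g)\omega}.
\]
The set $Y^T_\omega$ is defined in degree $D^T_\omega$, and
$[D^T]\le|T|\,[D]$. If $T=T(y)$ is not empty, then $y\in Y^T_{\phi(y)}$ and
$\dim_yY^T_{\phi(y)}\le j$. Summing over the possible sets $T$, we see that
the elements $y$ for which this dimension is at most $j-1$ contribute at
most $C_ta_{j-1}(n-t)[D]$ to \eqref{eq:split}.

Each remaining $y$ lies on a $j$-dimensional component $W_y$ of
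$Y^{T(y)}_{\phi(y)}$. For $g\in T(y)$ the variety $gW_y$ is contained in
$Y_{\phi(gy)}$ and passes through $gy\in\mathcal E_j$. Hence it is a
component of $Y_{\phi(gy)}$. Let $\mathcal V$ be the set of all
$j$-dimensional irreducible subvarieties of $G$, and let $f$ be the
indicator function of the pairs $(\omega,W)\in F\times\mathcal V$ such that
$W$ is a component of $Y_\omega$. We have shown that
\begin{equation}\label{eq:transport}
\mu^t(T(y))\le Mf(\phi(y),W_y),\qquad\text{where }
Mf(\omega,W)=\sum_g\mu^t(g)f(\phi(g)\omega,gW).
\end{equation}

We estimate $Mf$ in the mixed norms
\[
\n h_{u,v}=\bigg(\sum_{\omega\in F}\Big(\sum_{W\in\mathcal V}\deg(W)\,|h(\omega,W)|^v\Big)^{u/v}\bigg)^{1/u}.
\]
The operator $M$ is an average of isometries, so it has norm at most $1$
for each of them. For $\n\cdot_{2,2}$ it has norm at most $\rho^t$. Indeed,
the degree is constant on each $\Gamma$-orbit in $F\times\mathcal V$, and
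the stabilizer $\Lambda$ of $(\omega,W)$ is contained in $\Gamma\cap H$,
where $H=\{g\in G:gW=W\}$ is a proper algebraic subgroup. Replacing a
function on $\Gamma/\Lambda$ by its $\ell^2$-norms on the fibers over
$\Gamma/\Gamma\cap H$ shows that the norm of $\mu^t$ on
$\ell^2(\Gamma/\Lambda)$ is at most its norm on
$\ell^2(\Gamma/\Gamma\cap H)$.

We interpolate between these two bounds. Put
\[
b=\frac{(m-1)(m-j)}j\ge1,\qquad s=\frac{(m+1)(m-j)}m,\qquad
\text{so that }\ \frac1s=\frac{1-\theta}b+\frac\theta2 .
\]
Let $\Delta_\omega=\sum_W\deg(W)f(\omega,W)$, which is
$O(D_\omega^{m-j})$ by Lemma~\ref{lem:degrees}(1). Define
$f_0=\Delta_\omega^{-1/b}f$ and $f_1=\Delta_\omega^{j/(2(m-j))}f$, both
being zero where $f$ is zero. Then $f=f_0^{1-\theta}f_1^\theta$, and
\[
\n{f_0}_{\infty,b}\le1,\qquad
\n{f_1}_{2,2}^2=\sum_\omega\Delta_\omega^{m/(m-j)}\ll[D]^{m+1}.
\]
By H\"older's inequality $Mf\le(Mf_0)^{1-\theta}(Mf_1)^\theta$, and
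\begin{equation}\label{eq:mixed}
\n{Mf}_{m+1,s}\le\n{Mf_0}_{\infty,b}^{1-\theta}\n{Mf_1}_{2,2}^\theta\ll\rho^{\theta t}[D].
\end{equation}

For $\tau>0$ let $\Delta_\omega(\tau)$ be the total degree of the varieties
$W$ with $Mf(\omega,W)\ge\tau$. By Lemma~\ref{lem:degrees}(2), their union
lies in a proper subset of $G$ which is defined in some degree
$D'_\omega\ll\Delta_\omega(\tau)^{1/(m-j)}$. Since $(m+1)/s=m/(m-j)$,
Chebyshev's inequality gives $[D']\ll\n{Mf}_{m+1,s}/\tau$. By the
definition of $a_{m-1}$ and by \eqref{eq:mixed},
\[
\mu^{n-t}\left\{y:Mf(\phi(y),W_y)\ge\tau\right\}
\ll\tau^{-1}\rho^{\theta t}\,a_{m-1}(n-t)\,[D].
\]
The non-zero values of $Mf$ lie in $[c^t,1]$, where $c$ is the least
positive value of $\mu$. Summing over $O(t)$ dyadic values of $\tau$ and
using \eqref{eq:transport}, the remaining $y$ contribute
$O(t\rho^{\theta t}a_{m-1}(n-t)[D])$ to \eqref{eq:split}.
\end{proof}

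\begin{proof}[Proof of Proposition~\ref{prop:zero}]
Put $b_j(n)=\kappa^{-n}a_j(n)$ and $b^*(n)=\max_{n'\le n}b_{m-1}(n')$. We
claim that for every $j$ and $\epsilon>0$ there is $C_{j,\epsilon}$ with
\[
b_j(n)\le\epsilon\,b^*(n)+C_{j,\epsilon}\qquad\text{for all }n .
\]
For $j=0$ this follows from \eqref{eq:base}. For $j\ge1$, choose $t$ with
$Ct(\rho^\theta/\kappa)^t\le\epsilon/2$. For $n\ge t$,
Lemma~\ref{lem:recursion} gives
\[
b_j(n)\le\tfrac\epsilon2\,b^*(n)+C_t\kappa^{-t}\,b_{j-1}(n-t),
\]
and we apply the claim for $j-1$ with $\epsilon\kappa^t/(2C_t)$ in place of
$\epsilon$. For $n<t$ we use $a_j(n)\le1$. This proves the claim. With
$j=m-1$ and $\epsilon=1/2$ it gives $b^*(n)\le b^*(n)/2+C_{m-1,1/2}$, so
$b^*$ is bounded.
\end{proof}

\section{Adding One Prime to the Level}\label{sec:det}

For a finite set $I\subset G(\OO)$, a prime $\fp$ and $y\in G_\fp$, let
$N_I(\fp,y)$ be the number of elements of $I$ which reduce to $y$. The next
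lemma is the determinant method.

\begin{lem}\label{lem:det}
Let $n\ge1$, $D\ge0$ and $h=\dim\mathcal R_D$. Suppose that no non-zero
element of $\mathcal R_D$ vanishes on the set $B\subset\supp\mu^n$. Then
there is $I\subset B$ with $|I|=h$ such that for every finite set $\PP$ of
primes,
\[
\sum_{\fp\in\PP}\sum_{y\in G_\fp}N_I(\fp,y)^{1+1/m}\ll h\,(Dn+|\PP|).
\]
\end{lem}

\begin{proof}
The case $D=0$ is trivial, so let $D\ge1$. Choose monomials
$M_1,\dots,M_h$ of degree at most $D$ in the matrix entries which form a
basis of $\mathcal R_D$. By assumption there is
$I=\{\gamma_1,\dots,\gamma_h\}\subset B$ such that
$\xi=\det(M_i(\gamma_k))$ is a non-zero element of $\OO$. The entries of
the $\gamma_k$ have denominators dividing $a^{O(n)}$, and all their
conjugates are of size at most $e^{O(n)}$. Hence $a^{O(hDn)}\xi$ is a
non-zero algebraic integer whose conjugates are at most $h!\,e^{O(hDn)}$.
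As $\log h\ll D$, taking the norm gives
\begin{equation}\label{eq:height}
\sum_\fp v_\fp(\xi)\ll hDn .
\end{equation}

Fix $\fp$ and $y\in G_\fp$. Since $G$ is smooth, its completed local ring
at $y$ is $\OO_\fp[[z_1,\dots,z_m]]$. On the points reducing to $y$ the
coordinates $z_1,\dots,z_m$ take values in $\fp\OO_\fp$, and each $M_i$ is
a power series in them with coefficients in $\OO_\fp$. Consider the
$\ell=N_I(\fp,y)$ columns which belong to $y$, and expand an
$\ell\times\ell$ minor in these columns by multilinearity in the rows. Only
terms with $\ell$ distinct monomials in $z_1,\dots,z_m$ survive. So the
minor is divisible by $\fp^{e(\ell)}$, where $e(\ell)$ is the least
possible sum of the degrees of $\ell$ distinct monomials in $m$ variables.
We have $\ell^{1+1/m}\ll e(\ell)+\ell$.

Laplace expansion along these groups of columns gives
$v_\fp(\xi)\ge\sum_ye(N_I(\fp,y))$. Therefore
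$\sum_yN_I(\fp,y)^{1+1/m}\ll v_\fp(\xi)+h$, and we conclude by
\eqref{eq:height}.
\end{proof}

\begin{prop}\label{prop:oneprime}
Let $\rho^\theta<\kappa<1$, $n\ge1$ and $P\ge1$. Let $\fa$ be an ideal, and
let $\PP$ be a set of primes which do not divide $\fa$ and have norms in
$[P,2P)$. Then
\[
\sum_{\fp\in\PP}\n{\mu^n_{\fa\fp}}_{1+1/m}\ll(n+\log P)^2\,P
\left(\kappa^n+P^{-\frac m{m+1}}\n{\mu^n_\fa}_{1+1/m}\right),
\]
with an implied constant independent of $\fa$.
\end{prop}

\begin{proof}
Let $\phi\colon\Gamma\to G_\fa$ be the reduction map. By duality there are
functions $\psi_\fp\ge0$ on $G_{\fa\fp}=G_\fa\times G_\fp$, with
$\n{\psi_\fp}_{m+1}=1$, such that the left hand side equals
\[
\sum_\gamma\mu^n(\gamma)\Psi(\gamma),\qquad\text{where }
\Psi(\gamma)=\sum_{\fp\in\PP}\psi_\fp(\phi(\gamma),\gamma\bmod\fp).
\]
Note that $\Psi\le|\PP|\ll P$. For $\omega\in G_\fa$ define $w_\omega\ge0$
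by
\[
w_\omega^{m+1}=\frac1P\sum_{\fp\in\PP}\sum_{y\in G_\fp}\psi_\fp(\omega,y)^{m+1},
\qquad\text{so that }\sum_\omega w_\omega^{m+1}\ll1 .
\]

For $\tau>0$ consider the set
\[
B_{\omega,\tau}=\{\gamma\in\supp\mu^n:\phi(\gamma)=\omega,\ \Psi(\gamma)\ge\tau\}.
\]
Suppose that $0\le D\le P$ and that no non-zero element of $\mathcal R_D$
vanishes on $B_{\omega,\tau}$. Let $I$ be the subset given by
Lemma~\ref{lem:det}. By H\"older's inequality,
\[
h\tau\le\sum_{\gamma\in I}\Psi(\gamma)
=\sum_{\fp\in\PP}\sum_yN_I(\fp,y)\,\psi_\fp(\omega,y)
\ll(hnP)^{\frac m{m+1}}P^{\frac1{m+1}}w_\omega .
\]
Since $h\gg(D+1)^m$, there is a constant $C_1$ such that
\begin{equation}\label{eq:degree}
\tau\,(D+1)^{\frac m{m+1}}\le C_1nPw_\omega .
\end{equation}

Put $\tau_\omega=C_1nP^{1/(m+1)}w_\omega$, and assume that
$\tau>\tau_\omega$. Then \eqref{eq:degree} fails for $D=\lfloor P\rfloor$,
so some non-zero element of $\mathcal R_{\lfloor P\rfloor}$ vanishes on
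$B_{\omega,\tau}$. Let $D_\omega$ be the least degree of such an element,
and let $Y_\omega$ be the zero set of one of that degree. If
$D_\omega\ge1$, we can apply \eqref{eq:degree} with $D=D_\omega-1$. So in
all cases
\[
D_\omega^m\le\left(C_1nPw_\omega/\tau\right)^{m+1}.
\]
When $\tau\le\tau_\omega$ put $D_\omega=0$ and $Y_\omega=\emptyset$. Then
$[D]\ll nP/\tau$, and Proposition~\ref{prop:zero} gives
\begin{equation}\label{eq:level}
\mu^n\left\{\gamma:\Psi(\gamma)\ge\tau>\tau_{\phi(\gamma)}\right\}\ll\kappa^n\,nP/\tau .
\end{equation}

We now split the sum of $\mu^n(\gamma)\Psi(\gamma)$ into three parts. The
elements with $\Psi(\gamma)<\kappa^n$ contribute at most $\kappa^n$. Those
with $\Psi(\gamma)\le2\tau_{\phi(\gamma)}$ contribute
\[
\ll nP^{\frac1{m+1}}\sum_\omega\mu^n_\fa(\omega)w_\omega
\ll nP^{\frac1{m+1}}\n{\mu^n_\fa}_{1+1/m}.
\]
Every other $\gamma$ satisfies
$2\tau>\Psi(\gamma)\ge\tau>\tau_{\phi(\gamma)}$ for one of the
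$O(n+\log P)$ values $\tau=2^i\kappa^n\le|\PP|$, $i\ge0$. By
\eqref{eq:level}, each of these values contributes $O(nP\kappa^n)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:flat}}\label{sec:flat}

We may assume that $\kappa<1$ and $\epsilon<1$. It is enough to bound the
number of exceptional ideals with $Q\le|\fq|<2Q$, for large $Q$. In this
section $\n\cdot$ denotes the $\ell^{1+1/m}$-norm.

Let $n_0\ll\log Q$ be the least integer with
$\kappa^{n_0}\le Q^{-m/(m+1)}$, and fix $1\le n\le n_0$. Put
$\alpha=\epsilon/4$ and $A=24/\epsilon$, and write
$\fq=\fa\fp_1\cdots\fp_k$ as in Lemma~\ref{lem:rankin}. By that lemma we
may discard the ideals with $|\fa|>Q^\alpha$. The primes $\fp_i$ are
distinct and do not divide $\fa$, and
\[
k\le\frac{\log(2Q)}{A\log\log Q}.
\]

Fix $\fa$, $k$, and powers of two $P_1,\dots,P_k$ such that
$P_i\le|\fp_i|<2P_i$. For the choices that occur,
\[
2^{-k}Q^{1-\alpha}\le P_1\cdots P_k\le2Q/|\fa| .
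\]
Put $L=(\log Q)^3$. For $0\le i\le k$ let
\[
\Sigma_i=\frac1{L^iP_1\cdots P_i}\sum_{\fp_1,\dots,\fp_i}\n{\mu^n_{\fa\fp_1\cdots\fp_i}},
\]
where the sum is over distinct primes in the given ranges which do not
divide $\fa$. The number of its terms is at most $L^iP_1\cdots P_i$. Apply
Proposition~\ref{prop:oneprime} to the sum over $\fp_i$, with
$\fa\fp_1\cdots\fp_{i-1}$ in place of $\fa$. For large $Q$ we get
\[
\Sigma_i\le\kappa^n+P_i^{-\frac m{m+1}}\,\Sigma_{i-1}.
\]
Since $\Sigma_0\le1$, it follows that
\[
\Sigma_k\le k\kappa^n+(P_1\cdots P_k)^{-\frac m{m+1}}
\le k\kappa^n+2^kQ^{\alpha}Q^{-\frac m{m+1}}.
\]

We have $L^k\le(2Q)^{3/A}$ and $2^k=Q^{o(1)}$. There are at most $Q^{2/A}$
choices of $(k,P_1,\dots,P_k)$, and
$\sum_{|\fa|\le Q}1/|\fa|\ll\log Q$. Summing over all these choices, and
using $\alpha+6/A=\epsilon/2$, we obtain
\[
\sum_\fq\n{\mu^n_\fq}\ll Q^{1+\epsilon/2}\left(\kappa^n+Q^{-\frac m{m+1}}\right),
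\]
where the sum is over the ideals that were not discarded. By Markov's
inequality, all but $O(Q^{1-\epsilon/4}\log Q)$ of them satisfy
\[
\n{\mu^n_\fq}\le Q^{3\epsilon/4}\left(\kappa^n+Q^{-\frac m{m+1}}\right)
\qquad\text{for all }1\le n\le n_0 .
\]
The case $n=0$ is trivial. Convolution with a probability measure does not
increase the norm, so for $n>n_0$ we have
$\n{\mu^n_\fq}\le\n{\mu^{n_0}_\fq}\le2Q^{3\epsilon/4}Q^{-m/(m+1)}$. For
large $Q$ these bounds give the weak flattening property with parameters
$\kappa,\epsilon$, and the ideals that we have removed form a sparse set.
\qed

\end{document}
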